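\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\fF}{\mathfrak F}
\newcommand{\bj}{\mathbf j}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ave}{Ave}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mon}{Mon}

\title[Sharp bounds for small-depth circuits]{Finding dense submatrices and large cliques in random inputs. Sharp bounds for small-depth circuits}
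\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bhamidi, Gamarnik and Gong conjectured that no polynomial time algorithm beats the greedy procedure at finding a $k\times k$ submatrix with large average in an $n\times n$ Gaussian matrix. For all $k\to\infty$ with $k=n^{o(1)}$, we prove this for bounded-depth circuits, and for algorithms making $n^{o(1)}$ adaptive calls to such circuits. The latter class contains the greedy procedure. Moreover, for every $s$ and for tensors of every order, we determine the best value attainable with circuit size $n^{sk}$. It is an explicit curve joining the greedy value to the optimum. The same method settles Karp's clique problem for circuits of depth $o(\log n/\log\log n)$: for $1<\alpha<2$, size $n^{((\alpha-1)^2/2+o(1))\log_2n}$ is necessary and sufficient for finding a clique on $\alpha\log_2n$ vertices in $\mathbb G(n,1/2)$.
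\end{abstract}

\maketitle

\section{Introduction}

Fix $p\ge2$ and let $G\in(\mathbb R^n)^{\otimes p}$ have i.i.d.\ standard normal entries. The densest subtensor problem asks for sets $I_1,\dots,I_p\subset[n]$ of size $k$ for which
\[
\Ave(G_{I_1,\dots,I_p})=\frac1{k^p}\sum_{i_1\in I_1,\dots,i_p\in I_p}G_{i_1,\dots,i_p}
\]
is as large as possible. The case $p=2$ is the large average submatrix problem from biclustering. Throughout, $k\to\infty$ and $k=n^{o(1)}$, and we put
\[
\beta_n\triangleq\sqrt{2\log n/k^{p-1}}.
\]

The optimal average is $(\sqrt p+o(1))\beta_n$; see \cite{BDN} for matrices and \cite{Erba,HK} for tensors. The Incremental Greedy Procedure ($\mathcal{IGP}$) of Gamarnik and Li \cite{GL}, which repeatedly adds the best available index, reaches $(\frac{2p}{p+1}-o(1))\beta_n$ \cite{GL,BGG}. Bhamidi, Gamarnik and Gong \cite{BGG} showed that no online algorithm does better, and conjectured that no polynomial time algorithm does.

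This conjecture is the Gaussian counterpart of a question asked by Karp in 1976 \cite{Karp}. The largest clique of $\mathbb G(n,1/2)$ has about $2\log_2n$ vertices, and greedy search finds about $\log_2n$ \cite{GM}. Can $(1+\epsilon)\log_2n$ be reached efficiently? Negative answers are known for the Metropolis process \cite{Jerrum}, for online algorithms with limited look-ahead \cite{GKW}, and for polynomials of degree $o(\log^2n)$ \cite{HS}. The last class is not known to contain the greedy algorithm, which is unstable \cite{GKW}. Online lower bounds do cover greedy algorithms, but they restrict access to the input rather than the amount of computation.

Either hardness conjecture in full would imply $P\ne NP$. We prove both for circuits of small depth, which see the entire input, and for adaptive algorithms built from such circuits. In this model we also find the exact cost of going beyond greedy. The best average attainable with size $n^{(s+o(1))k}$ is $(\Phi_p(s)+o(1))\beta_n$ for an explicit function $\Phi_p$. For matrices,
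\[
\Phi_2(s)=b^{-1/2}+\tfrac13\big(b^{3/2}-s^{3/2}\big),\qquad\text{where }b+b^{-1}=2+s,\quad b\le1,
\]
which increases from the greedy value $4/3$ at $s=0$ to the optimal value $\sqrt2$ at $s=1/2$. For cliques on $\alpha\log_2n$ vertices the required size is $n^{((\alpha-1)^2/2+o(1))\log_2n}$.

The closest earlier circuit bounds concern \emph{detecting} a clique. Following Beame \cite{Beame}, Rossman \cite{Ros08} proved that bounded-depth circuits need size $n^{k/4}$ to detect a $k$-clique, for constant $k$, in a random graph at the threshold density. Amano \cite{Amano} and Li, Razborov and Rossman \cite{LRR} treated other patterns and gave nearly matching circuits. Recently Chukhin \cite{Chukhin} extended the lower bounds to cliques and hypercliques of growing size. The exponents in \cite{Chukhin} agree with the right endpoints of our curves, where solutions barely exist. These proofs plant a solution in an instance that has none, so that the circuit is forced to notice it. In our problems solutions are abundant and the algorithm may ignore any given one. Circuit lower bounds in such a regime were obtained by Gamarnik, Jagannath and Wein \cite{GJW} for sparse random graphs, using stability and the overlap gap property. We use neither.

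Our proof shows that a small circuit is subject to nearly the same constraints as an online algorithm. We attach to each vertex a Boolean variable which resamples all entries containing that vertex, and expand every gate as a polynomial in these variables. Given the output $K$ and a size $r$, we trace monomials down from the output until we find sets $A,B\subset K$ with $|A|,|B|\le r\le|A\cup B|$. The switching lemma shows that few pairs $(A,B)$ can arise. Whether a pair can arise is independent of the entries of $K$ lying in neither $A$ nor $B$, so these entries obey a first moment bound. Combining the bounds for many values of $r$ gives a convex program with value $\Phi_p(s)$, and its optimizer tells us how to design the matching algorithm.

Locating a gate at which two small pieces of a clique merge is Rossman's idea, and doing so with monomials, in edge variables, is due to Chukhin. The new ingredients here are the vertex resampling, which accommodates real entries and adaptivity, the first moment bound on the entries \emph{outside} the two pieces, and the matching upper and lower bounds across all scales.

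\subsection{Notation}
We describe both problems by a vertex set $V$ and i.i.d.\ variables $G_e$ indexed by certain subsets $e\subset V$, called \emph{entries}. For graphs, $V=[n]$ and the entries are the pairs. For tensors, $V$ is the disjoint union of $p$ copies $V_1,\dots,V_p$ of $[n]$, and an entry has one vertex in each. A solution is a set $K$ of $m$ vertices. For tensors $m=pk$ and $|K\cap V_i|=k$, and $\Ave(K)$ is the average of $G_e$ over $e\subset K$.

Circuits have NOT gates and AND and OR gates of unbounded fan-in. The \emph{size} is the total number of inputs, gates and wires. The \emph{depth} is the largest number of AND and OR gates on a path. We write whp for ``with probability $1-o(1)$'', and $n$ is always assumed large.

Section \ref{sec:results} states the results. Sections \ref{sec:pos} and \ref{sec:neg} prove the upper and lower bounds.

\section{Main results}\label{sec:results}

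Let $s_p=(p-1)p^{-1/(p-1)}$. For $s\in[0,s_p]$ define $a=a(s)$ and $b=b(s)\in(0,1]$ by
\begin{equation}\label{eq:ab}
a=\frac{s}{p-1},\qquad b^{1-p}+(p-1)b=p+s .
\end{equation}
The left side of the second equation decreases on $(0,1]$, so $b$ is unique and $a\le p^{-1/(p-1)}\le b$. Set
\begin{equation}\label{eq:Phi}
\Phi_p(s)\triangleq b^{-\frac{p-1}2}+\frac{p-1}{p+1}\Big(b^{\frac{p+1}2}-a^{\frac{p+1}2}\Big).
\end{equation}
This function is continuous, with $\Phi_p(0)=\frac{2p}{p+1}$ and $\Phi_p(s_p)=\sqrt p$. On $(0,s_p)$ its derivative is $\frac12(b^{(p-1)/2}-a^{(p-1)/2})>0$.

\subsection{Positive side: pruned search}
Both algorithms build a solution as a sequence $(\omega_1,\dots,\omega_\ell)\in\Omega_1\times\dots\times\Omega_\ell$. They keep all partial solutions that pass prescribed tests $\mathsf T_1,\dots,\mathsf T_\ell$. For tensors, the tests ask for less than the greedy gain during the first $ak$ steps, so the list grows to size about $n^{sk}$. They ask for the greedy gain until step $bk$, and for more afterwards, which uses up the list.

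\begin{algorithm}[h]
\caption{Pruned search}\label{alg}
\begin{algorithmic}[1]
\State \textbf{Initialize:} a list containing only the empty sequence.
\For{$j=1,\dots,\ell$}
\State Extend every sequence in the list by every $\omega_j\in\Omega_j$.
\State Keep the extended sequences that pass $\mathsf T_j$.
\EndFor
\State \textbf{Return} any sequence in the list.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:pos}
Fix $\epsilon>0$. There are circuits of constant depth with the following properties.
\begin{enumerate}
\item[(a)] For $s\in[0,s_p]$, a circuit of size at most $n^{(s+\epsilon)k}$, reading $O(\log n)$ bits of each entry, whp outputs a subtensor with average at least $(\Phi_p(s)-\epsilon)\beta_n$.
\item[(b)] For $\alpha\in(1,2)$, a circuit of size at most $n^{((\alpha-1)^2/2+\epsilon)\log_2n}$ whp outputs a clique on $\lceil\alpha\log_2n\rceil$ vertices in $\mathbb G(n,1/2)$.
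\end{enumerate}
\end{theorem}

As a sequential running time, the exponent in (b) is folklore; see \cite{Ros10} for its analogue in sparse graphs.

\subsection{Computational hardness for shallow algorithms}
Our lower bounds apply to a model which is stronger than circuits.

\begin{definition}\label{def:alg}
A \emph{local test} with support $Y\subset V$ is a measurable Boolean function of $(G_e)_{e\subset Y}$. For $S,d,w\ge1$, an \emph{$(S,d,w)$-algorithm} $\cA$ is a binary decision tree of depth at most $w$ such that:
\begin{enumerate}
\item[(a)] each internal node $z$ branches on the value of a circuit $C_z$ of size at most $S$ and depth at most $d$, whose inputs are local tests with supports of size at most $w$;
\item[(b)] each leaf $z$ is labelled by a solution $K_z$, and $\cA(G)$ is the label of the leaf reached.
\end{enumerate}
A randomized algorithm is a mixture of such trees, independent of $G$. A sequence of $(S,d,w)$-algorithms is \emph{shallow, of size $S$}, if
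\begin{equation}\label{eq:shallow}
d\log(wm\log n)=o(\log n).
\end{equation}
\end{definition}

Condition \eqref{eq:shallow} allows any constant $d$ with $w=n^{o(1)}$. If $m$ and $w$ are polylogarithmic, it allows any $d=o(\log n/\log\log n)$. Computation between calls and inside local tests is free.

A circuit that writes down the names of $m$ vertices is an $(S,d,O(m\log n))$-algorithm, since the tree can read its output bits in turn. Thus the circuits of Theorem \ref{thm:pos} are shallow. So is $\mathcal{IGP}$. Each bit of the next index it selects is an OR over indices $j$ of an AND over $j'$ of the local test ``$j$ is better than $j'$\,'', which makes it an $(O(n^2),2,O(k\log n))$-algorithm. The same argument covers the greedy clique algorithm. It also covers any local search making $n^{o(1)}$ moves, each to the best of polynomially many candidate solutions.

\begin{theorem}\label{thm:tensor}
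For every $s\in[0,s_p)$ and $\epsilon>0$ there is $c=c(p,s,\epsilon)>0$ such that every shallow algorithm $\cA$ of size at most $n^{(s+o(1))k}$ satisfies, for large $n$,
\[
\PP\big[\Ave(\cA(G))\ge(\Phi_p(s)+\epsilon)\beta_n\big]\le\exp(-ck\log n).
\]
In particular, no shallow algorithm of size $n^{o(k)}$ improves on the constant $\frac{2p}{p+1}$.
\end{theorem}

\begin{theorem}\label{thm:clique}
Let $\alpha\in(1,2)$, $m=\lceil\alpha\log_2n\rceil$ and $G\sim\mathbb G(n,1/2)$. Every shallow algorithm $\cA$ of size $S$ satisfies
\[
\PP\big[\cA(G)\text{ is a clique on $m$ vertices}\big]\le S\cdot n^{-\left(\frac{(\alpha-1)^2}2-o(1)\right)\log_2n}.
\]
\end{theorem}

\subsection{Discussion}
Since $\Phi_p'(0+)=1/2$, improving the greedy constant by a small $\delta$ costs size about $n^{2\delta k}$, whatever the order of the tensor. The success probabilities above are superpolynomially small for algorithms of polynomial size, so polynomially many restarts do not help.

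The depth range in Theorem \ref{thm:clique} ends at a well-known barrier. Polynomial-size formulas can be rewritten as polynomial-size circuits of depth $O(\log n/\log\log n)$, so an extension to all such depths would show that $NP$ is not contained in nonuniform $NC^1$.

The conjectures for unrestricted polynomial time remain open. Shallow algorithms cannot add up polynomially many entries exactly, so our theorems do not cover spectral or algebraic methods, and we make no claim that the exponents are optimal for those. The online algorithms of \cite{BGG} may compute arbitrarily on the revealed part of the input, so their class and ours are incomparable.

\section{Positive side: analysis of pruned search}\label{sec:pos}

We begin with the profile behind $\Phi_p$, which is also used in Section \ref{sec:neg}. Let $\nu(dx)=px^{p-1}dx$ on $[0,1]$. This is the law of the largest coordinate of a uniform point of $[0,1]^p$. For $s\in(0,s_p]$ put
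\[
u_s(x)=\big(\min\{b,\max\{a,x\}\}\big)^{-\frac{p-1}2},\qquad \Psi_s(x)=\int_x^1u_s^2\,d\nu .
\]

\begin{lemma}\label{lem:profile}
We have $\int u_s\,d\nu=\Phi_p(s)$ and $\Psi_s(0)=p$. Moreover $0\le\Psi_s(x)-p(1-x)\le s$ on $[0,1]$, with equality on the right for $x\in[a,b]$.
\end{lemma}

\begin{proof}
The integrals of $u_s$ over $[0,a]$, $[a,b]$ and $[b,1]$ are $a^{(p+1)/2}$, $\frac{2p}{p+1}(b^{(p+1)/2}-a^{(p+1)/2})$ and $(1-b^p)b^{-(p-1)/2}$. They sum to \eqref{eq:Phi}. The function $\Psi_s(x)-p(1-x)$ vanishes at $1$ and has derivative $p(1-x^{p-1}u_s(x)^2)$. Hence it increases by $(p-1)a=s$ on $[0,a]$, is constant on $[a,b]$, and decreases by $b^{1-p}(1-b^p)-p(1-b)=s$ on $[b,1]$.
\end{proof}

The next lemma runs Algorithm \ref{alg} in constant depth, in the spirit of the circuits of \cite{Amano,LRR}.

\begin{lemma}\label{lem:implement}
Let $\ell\to\infty$, $\ell\le n$ and $|\Omega_j|\le n^p$. Suppose that all tests $\mathsf T_j$, as functions of the input bits and the sequence, have circuits of a fixed depth and size $n^{o(\ell)}$. Suppose that whp some full sequence has all its prefixes pass their tests, and at most $\Lambda$ sequences pass each test. Then for every $\eta>0$ there is a circuit of constant depth and size at most $\Lambda n^{\eta\ell}$ which whp outputs a sequence passing $\mathsf T_\ell$.
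\end{lemma}

\begin{proof}
Fix an integer $N>2p/\eta$ and let $j_i=\lfloor i\ell/N\rfloor$. We use $\Lambda'=\lceil n\Lambda\rceil$ registers. After stage $i$, the occupied registers hold distinct sequences of length $j_i$ that pass $\mathsf T_{j_i}$. Initially one register is occupied, by the empty sequence.

In stage $i$, pair each register with each of the $R\le n^{p\lceil\ell/N\rceil}$ continuations to length $j_i$. Call a pair live if the register is occupied and the extended sequence passes $\mathsf T_{j_i}$. Divide the $\Lambda'R$ pairs into $\Lambda'$ groups of size $R$ by a uniformly random partition, wired into the circuit. Each group writes its first live pair, if there is one, to a new register. A stage has constant depth and size $\Lambda'R^2n^{o(\ell)}$.

Fix an input satisfying the hypotheses and a sequence $\omega$ whose prefixes all pass. The prefix of $\omega$ is lost in stage $i$ only if one of at most $\Lambda$ other live pairs falls in its group. This has probability at most $\Lambda/\Lambda'\le1/n$. So whp a register is occupied after stage $N$, and we output the first such register. By averaging, the partitions can be fixed.
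\end{proof}

\subsection{Subtensors}
As $\Phi_p$ is increasing, it suffices to treat $s>0$. Let $n'=\lfloor n/k\rfloor$, take disjoint sets $P_1,\dots,P_k\subset[n]$ of size $n'$, and let $\Omega_j=P_j^p$. A sequence $\omega=(\omega_1,\dots,\omega_k)$ selects a subtensor. Its entry at position $\bj=(j_1,\dots,j_p)\in[k]^p$ is $G_\omega(\bj)=G_{\omega_{j_1}(1),\dots,\omega_{j_p}(p)}$. Define target means
\[
\mu_\bj=\beta'u_s\big(\max_ij_i/k\big),\qquad\beta'=\sqrt{2\log n'/k^{p-1}}=(1+o(1))\beta_n,
\]
and the statistics
\[
X_0(\omega)=\beta'\sum_{\bj\in[k]^p}(G_\omega(\bj)-\mu_\bj),\qquad X_j(\omega)=\sum_{\bj\in[j]^p}\mu_\bj(G_\omega(\bj)-\mu_\bj)\quad(1\le j\le k).
\]

For a tuple $J=(J_1,\dots,J_p)$ of subsets of $[k]$, write $|J|=\sum_i|J_i|$ and $c(J)=\frac12\sum_{\bj\in J}\mu_\bj^2$, where $\bj\in J$ means $\bj\in\prod_iJ_i$. Let $x=|J|/(pk)$. By AM--GM, the cubes $\prod_i(\frac{j_i-1}k,\frac{j_i}k]$ with $\bj\in J$ have total volume at most $x^p$. Since $u_s$ is nonincreasing, the integral of $u_s(\max_iy_i)^2$ over these cubes is at most its integral over $[0,x]^p$. Lemma \ref{lem:profile} therefore gives
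\begin{equation}\label{eq:cost-upper}
c(J)\le k\log n'\int_0^xu_s^2\,d\nu\le|J|\log n'.
\end{equation}
For $c_j\triangleq c([j],\dots,[j])$, the same lemma and the uniform continuity of $u_s$ give, uniformly in $j$,
\begin{equation}\label{eq:cost-lower}
c_j\ge(pj-sk-o(k))\log n'.
\end{equation}

We show that the targets can be met. The proof obtains a weak probability bound by planting and then boosts it by concentration, as in \cite{Frieze}.

\begin{lemma}\label{lem:exist}
Let $F=\max_\omega\min_{0\le j\le k}X_j(\omega)$. For every $\eta>0$, whp $F\ge-\eta k\log n$.
\end{lemma}

\begin{proof}
Under a measure $\QQ$, choose $\omega^*$ uniformly and add $\mu_\bj$ to the entry $G_{\omega^*}(\bj)$ for every $\bj$. The law of $G$ under $\QQ$ has density
\[
\mathcal L=(n')^{-pk}\sum_\omega\exp\Big(\sum_\bj\mu_\bj G_\omega(\bj)-c_k\Big)
\]
with respect to $\PP$. Put $\xi_\bj=G_{\omega^*}(\bj)-\mu_\bj$ and $\Gamma=2pk\sqrt{\log n}$. Let $\mathcal H$ be the event that $|\beta'\sum_\bj\xi_\bj|\le\Gamma$ and $|\sum_{\bj\in J}\mu_\bj\xi_\bj|\le\Gamma$ for all $J$. These sums are centered Gaussians of variance at most $2pk\log n$, by \eqref{eq:cost-upper}. So $\QQ[\mathcal H^c]\le2(2^{pk}+1)e^{-pk}\le1/4$. On $\mathcal H$ we have $F\ge-\Gamma$.

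Given $\omega$, let $J_i=\{j:\omega_j(i)=\omega_j^*(i)\}$. At most $(n')^{pk-|J|}$ sequences give the same $J$. The entries $G_\omega(\bj)$ with $\bj\notin J$ lie outside the planted subtensor. Hence the term of $\omega$ in the sum defining $\mathcal L$ has conditional mean $\exp(c(J)+\sum_{\bj\in J}\mu_\bj\xi_\bj)$ given $(\omega^*,\xi)$. By \eqref{eq:cost-upper}, $\EE_\QQ[\mathcal L\one_{\mathcal H}]\le2^{pk}e^\Gamma$. Markov's inequality yields $\QQ[F\ge-\Gamma,\ \mathcal L\le2^{pk+2}e^\Gamma]\ge1/2$, and so
\[
\PP[F\ge-\Gamma]\ge2^{-pk-3}e^{-\Gamma}\ge e^{-2\Gamma}.
\]
The function $F$ is $\sqrt{2pk\log n}$-Lipschitz in $G$, so $\PP[\pm(F-\EE F)\ge y]\le\exp(-y^2/(4pk\log n))$ for $y\ge0$. The upper tail bound forces $\EE F\ge-\Gamma-\sqrt{8pk\Gamma\log n}=-o(k\log n)$. The lower tail bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}(a)]
Let $\eta=\epsilon/3$. The test $\mathsf T_j$ is $X_j\ge-\eta k\log n$, and $\mathsf T_k$ also requires $X_0\ge-\eta k\log n$. We evaluate the tests on entries truncated to $[-n,n]$ and rounded to precision $1/n$. Whp this changes every $X_j(\omega)$ by at most $1$. By Lemma \ref{lem:exist} with $\eta/2$, whp some sequence passes all tests.

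For $j\ge1$ we have $\EE e^{X_j}=e^{-c_j}$. By \eqref{eq:cost-lower}, the expected number of sequences of length $j$ with $X_j\ge-\eta k\log n-1$ is at most
\[
(n')^{pj}e^{1-c_j}n^{\eta k}\le n^{(s+\eta+o(1))k}.
\]
So whp at most $\Lambda=n^{(s+2\eta)k}$ sequences pass each test. By the condition on $X_0$, a sequence passing $\mathsf T_k$ has average at least $(\int u_s\,d\nu-\eta/2-o(1))\beta'\ge(\Phi_p(s)-\epsilon)\beta_n$.

It remains to build circuits for the tests. The entries named by a sequence can be fetched in constant depth and size $n^{O(1)}$. Each inequality is then a linear threshold function of $H=O(k^p\log n)$ bits. Such a function has a fan-in two circuit of polynomial size and depth $O(\log H)$, because it has integer weights of $O(H\log H)$ bits \cite{Muroga} and iterated addition is in $NC^1$ \cite{Vollmer}. Cut this circuit into $O(p)$ layers of depth at most $\frac1{2p}\log_2H$, and write each layer in disjunctive normal form. The result has constant depth and size $\exp(O(H^{1/(2p)}))=n^{o(k)}$. Now apply Lemma \ref{lem:implement}.
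\end{proof}

\subsection{Cliques}
\begin{proof}[Proof of Theorem \ref{thm:pos}(b)]
Let $m=\lceil\alpha\log_2n\rceil$, $h=\lfloor\log_2(n/m^3)\rfloor$ and $j_0=2h+1-m\in[0,h]$. Take disjoint sets $\Omega_1,\dots,\Omega_m\subset[n]$ of sizes $n_i=m^22^{i-1}$ for $i\le j_0$ and $n_i=m^22^h$ for $i>j_0$. The test $\mathsf T_j$ checks that $\omega_1,\dots,\omega_j$ form a clique. The expected number of sequences passing it is
\[
E_j=2^{-\binom j2}\prod_{i\le j}n_i=m^{2j}2^{\Delta_j},\qquad\Delta_j=\sum_{j_0<i\le j}(h+1-i).
\]
The summands of $\Delta_m$ decrease from $m-h-1$ to $-(m-h-1)$, so $0\le\Delta_j\le\binom{m-h}2$. By Markov's inequality, whp at most $nm^{2m}2^{\binom{m-h}2}=n^{((\alpha-1)^2/2+o(1))\log_2n}$ sequences pass each test.

Let $Z$ count the sequences passing $\mathsf T_m$. Classify pairs of sequences by the set $J$ of positions where they agree. As $n_i$ is nondecreasing,
\[
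\frac{\EE Z^2}{(\EE Z)^2}\le\sum_{J\subset[m]}\frac{2^{\binom{|J|}2}}{\prod_{i\in J}n_i}\le\sum_{J\subset[m]}\frac1{E_{|J|}}\le(1+m^{-2})^m=1+o(1).
\]
Thus $Z>0$ whp, and Lemma \ref{lem:implement} applies.
\end{proof}

\section{Negative side: obstruction via vertex resampling}\label{sec:neg}

By conditioning on the internal randomness, we may fix a deterministic $(S,d,w)$-algorithm $\cA$. Put
\[
t=\big\lceil w+1+\log_2S+2m\log_2(|V|+1)\big\rceil.
\]
In both theorems we may assume $S\le n^m$. Then $t=O(w+m\log n)$, and \eqref{eq:shallow} gives
\begin{equation}\label{eq:loss}
(10t)^{(d+5)m}=n^{o(m)}.
\end{equation}

\subsection{Shallow algorithms cannot look ahead}

\begin{definition}
Let $K$ be a solution and $0\le r\le m$ an integer. An \emph{$r$-split} of $K$ is a pair $A,B\subset K$ with $|A|,|B|\le r\le|A\cup B|$. For any $A,B\subset K$, let $\Out(K,A,B)$ be the set of entries $e\subset K$ with $e\not\subset A$ and $e\not\subset B$.
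\end{definition}

\begin{proposition}\label{prop:main}
For each solution $K$ and each $A,B\subset K$, let $\cE(K,A,B)$ be an event determined by $(G_e)_{e\in\Out(K,A,B)}$. Suppose that
\[
\sum_{K\supset A\cup B}\PP[\cE(K,A,B)]\le\pi\qquad\text{for all }A,B.
\]
Call a split $(A,B)$ of $K$ \emph{typical} if none of $\cE(K,A,B)$, $\cE(K,A,A)$, $\cE(K,B,B)$ occurs. Let $\fF$ be the event that, for some $0\le r\le m$, the output $\cA(G)$ has no typical $r$-split. Then
\[
\PP[\fF]\le S(10t)^{(d+5)m}\,\pi .
\]
\end{proposition}

The proof uses a family of correlated instances. For each entry $e$ and each $T\subset e$, take an independent copy $G_{e,T}$ of $G_e$. For $U\subset V$ define the instance $G^U$ by
\[
G^U_e=G_{e,e\cap U}.
\]
Each $G^U$ has the law of $G$. For a function $f$ of an instance, $U\mapsto f(G^U)$ is a multilinear polynomial in the bits $x_v=\one[v\in U]$. The coefficient of $\prod_{v\in W}x_v$ is
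\begin{equation}\label{eq:mobius}
\sum_{U\subset W}(-1)^{|W\setminus U|}f(G^U).
\end{equation}
Let $\Mon(f)$ be the random family of sets $W$ for which this is nonzero. We call them the monomials of $f$. Every monomial of a product $fg$ is the union of a monomial of $f$ and a monomial of $g$.

Replace each AND or OR gate of each $C_z$ by a chain of fan-in two gates, computing the AND or OR of the initial segments of its inputs. Counting local tests as gates, $C_z$ now has at most $S$ gates. For a leaf $z$, let $C_z$ consist of one constant local test, with its support declared to be $K_z$. Let $\rho_z$ be the indicator that the algorithm visits the node $z$. For a gate $g$, put
\[
\cM(g)=\begin{cases}\{W:W\subset Y\}&\text{if $g$ is a local test with support $Y$},\\ \Mon(g)\cup\{\emptyset\}&\text{otherwise.}\end{cases}
\]
In both cases $\cM(g)$ contains $\Mon(g)\cup\Mon(1-g)=\Mon(g)\cup\{\emptyset\}$.

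\begin{definition}
A pair $(A,B)$ with $|A\cup B|\le m$ is a \emph{candidate} if
\[
A=W_0\cup W_1,\quad B=W_0\cup W_2,\qquad W_0\in\Mon(\rho_z),\quad W_1\in\cM(g_1),\quad W_2\in\cM(g_2),
\]
for some node $z$ and gates $g_1,g_2$ of $C_z$ which are either equal or the two inputs of one gate. Let $\cC$ be the set of candidates.
\end{definition}

Note that $(A,B)\in\cC$ implies $(A,A),(B,B)\in\cC$. We first show that the output contains candidates at all scales, and then that candidates are few.

\begin{lemma}\label{lem:descent}
If $\cA(G^K)=K$, then for every $0\le r\le m$ some $r$-split of $K$ is a candidate.
\end{lemma}

\begin{proof}
At the root $\Mon(\rho_z)=\{\emptyset\}$, so $(\emptyset,\emptyset)\in\cC$ and we may assume $r\ge1$. For a gate $g$ of $C_z$, call $(z,g)$ heavy if there are $W_0\in\Mon(\rho_z)$ and $W\in\cM(g)$ with $W_0\cup W\subset K$ and $|W_0\cup W|\ge r$. Heavy pairs exist. Indeed, if $z$ is the leaf reached on $G^K$, then $\rho_z(G^K)=1$, so $\rho_z$ has a monomial $W_0\subset K$, and we can take $W=K$.

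Choose a heavy pair with $z$ as close to the root as possible, and then with $g$ as early as possible in a topological order of $C_z$. Let $W_0,W$ be as above. We claim that $|W_0|<r$. Otherwise $z$ is not the root, and $\rho_z$ equals $\rho_{z'}g'$ or $\rho_{z'}(1-g')$, where $z'$ is the parent of $z$ and $g'$ is the output gate of $C_{z'}$. Then $W_0$ is the union of a member of $\Mon(\rho_{z'})$ and a member of $\cM(g')$. So $(z',g')$ is heavy, a contradiction.

If $g$ is a local test, choose $W_1\subset W$ with $|W_0\cup W_1|=r$ and take $A=B=W_0\cup W_1$. The gate $g$ cannot be the negation of a gate $g_1$, since then $\cM(g)\subset\cM(g_1)$. In the remaining case $g$ is $g_1g_2$ or $g_1+g_2-g_1g_2$, so $W=W_1\cup W_2$ with $W_i\in\cM(g_i)$. Neither $(z,g_i)$ is heavy, so $|W_0\cup W_i|<r$. Hence $(W_0\cup W_1,W_0\cup W_2)$ is an $r$-split.
\end{proof}

\begin{lemma}\label{lem:tree}
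Let $f$ be a function of Boolean variables, with arbitrary values, computed by a decision tree of depth at most $D$. There are at most $(2D+1)^m$ pairs $(y,W)$ such that $|W|\le m$ and $W$ is a monomial of $\one[f=y]$.
\end{lemma}

\begin{proof}
We may assume that no path queries a variable twice. The function $\one[f=y]$ is a sum over the paths with output $y$. Each term is the product of $x_v$ over variables answered $1$ and of $1-x_v$ over variables answered $0$. So for each pair $(y,W)$ there is a path with output $y$ which queries all of $W$ and answers $0$ outside $W$. Record the positions of the variables of $W$ on this path, together with their answers. This record determines the path, and hence $y$ and $W$. It can be written as a word of length $m$ over an alphabet of size $2D+1$.
\end{proof}

We use H\aa stad's switching lemma \cite{Hastad} in the form stated in \cite[Section 4.4]{OD}. A \emph{$q$-random restriction} independently leaves each variable free with probability $q$, and otherwise fixes it to a uniform bit. If $f$ has a CNF or DNF of width at most $t$, then the restricted function has decision tree depth at least $D$ with probability at most $(5qt)^D$.

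\begin{lemma}\label{lem:count}
We have $\EE|\cC|\le S(10t)^{(d+5)m}$.
\end{lemma}

\begin{proof}
Condition on all $G_{e,T}$, and view each gate as a function of $(x_v)_{v\in V}$. A local test depends only on the bits in its support, so it has decision tree depth at most $t$. Apply $d$ successive $\frac1{10t}$-random restrictions. Suppose that after $i-1$ of them, all gates of original depth less than $i$ have decision tree depth at most $t$. A gate in the chain replacing an AND or OR gate of depth $i$ is an AND or an OR of such gates. It therefore has a CNF or DNF of width $t$. After the next restriction its decision tree depth is at most $t$, except with probability $2^{-t}$. Negations and further restrictions do not increase this depth. So all gates of all the circuits end with decision tree depth at most $t$, except with probability
\begin{equation}\label{eq:fail}
2^{w+1}S\,2^{-t}\le(|V|+1)^{-2m}.
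\end{equation}

Let $L$ be the final set of free variables and $Z$ the set of variables fixed to $1$. The set $L$ contains each vertex independently with probability $q=(10t)^{-d}$. Now remove the conditioning. For fixed $L$ and $Z$, the families $(G^{U\cup Z})_{U\subset L}$ and $(G^U)_{U\subset L}$ have the same law. Therefore \eqref{eq:fail} also bounds the failure probability of the event $\mathcal D$ that, for every gate $g$, the function $U\mapsto g(G^U)$ on subsets of $L$ has decision tree depth at most $t$.

On $\mathcal D$ we count the candidates with $A\cup B\subset L$. By \eqref{eq:mobius}, monomials inside $L$ depend only on the values on subsets of $L$. For each $0\le i\le w$, the node reached by $\cA$ on $G^U$ after $i$ steps (or the leaf, if it stops earlier) is computed by a decision tree of depth at most $wt$. By Lemma \ref{lem:tree}, there are at most $(w+1)(2wt+1)^m\le t(2t^2)^m$ choices of $(z,W_0)$. Given $z$, there are at most $3S$ choices of $(g_1,g_2)$. There are then at most $(2t+1)^m$ choices for each of $W_1,W_2$, by Lemma \ref{lem:tree} or because supports have size at most $t$. The total is at most $3St(18t^4)^m$.

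Off $\mathcal D$ there are at most $(|V|+1)^{2m}$ candidates. Since $L$ is independent of $\cC$,
\[
q^m\,\EE|\cC|\le\EE\big|\{(A,B)\in\cC:A\cup B\subset L\}\big|\le3St(18t^4)^m+1\le S(10t)^{5m}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We regard events as sets of instances. Since every $G^K$ has the law of $G$,
\[
\PP[\fF]=\sum_K\PP\big[\cA(G^K)=K,\ G^K\in\fF\big].
\]
On the event in the sum, Lemma \ref{lem:descent} gives a candidate split of $K$ which is not typical in $G^K$. Its two diagonal pairs are also candidates. So $G^K\in\cE(K,A,B)$ for some $(A,B)\in\cC$ with $A,B\subset K$.

Fix $K,A,B$. By \eqref{eq:mobius}, the event $(A,B)\in\cC$ depends only on the variables $G_{e,T}$ with $T\subset A$ or $T\subset B$. The event $G^K\in\cE(K,A,B)$ depends only on the variables $G_{e,e}$ with $e\not\subset A$ and $e\not\subset B$. The two events are thus independent, and
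\[
\PP[\fF]\le\sum_{A,B}\PP[(A,B)\in\cC]\sum_{K\supset A\cup B}\PP[\cE(K,A,B)]\le\pi\,\EE|\cC|.
\]
Lemma \ref{lem:count} finishes the proof.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:clique}}
Let $r=\lceil\log_2n\rceil$. If $(A,B)$ is an $r$-split of $K$, let $\cE(K,A,B)$ be the event that all pairs in $\Out(K,A,B)$ are edges. Otherwise let it be empty. A clique has no typical $r$-split, so the success probability is at most $\PP[\fF]$.

Fix an $r$-split and let $v=|A\cup B|$. List the vertices of $K$ with $A$ first, then $B\setminus A$, then the rest, and consider the vertex with $i$ predecessors. If $r\le i<v$, it lies in $B\setminus A$, and at least $i-r$ of its pairs with predecessors are in $\Out(K,A,B)$. If $i\ge v$, all $i$ of them are. There are at most $n^{m-v}$ sets $K\supset A\cup B$, and $n\le2^r$. Hence
\[
\sum_{K\supset A\cup B}\PP[\cE(K,A,B)]\le\prod_{i=r}^{v-1}2^{r-i}\prod_{i=v}^{m-1}n2^{-i}\le2^{-\binom{m-r}2}=n^{-\left(\frac{(\alpha-1)^2}2-o(1)\right)\log_2n}.
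\]
The theorem follows from Proposition \ref{prop:main} and \eqref{eq:loss}.\qed

\subsection{Completing the proof of Theorem \ref{thm:tensor}}
A split of a subtensor consists of two boxes, which may be very unbalanced. The next lemma shows that this is no better for the algorithm than a single cube. We write $\langle\cdot\rangle$ for the average over the $k^p$ entries of $K$.

\begin{lemma}\label{lem:boxes}
Let $(A,B)$ be an $r$-split of $K$. After possibly exchanging $A$ and $B$, there is $\lambda\in[0,1]$ such that $(1-\lambda)|A|+\lambda|A\cup B|=r$ and
\[
\phi\triangleq(1-\lambda)\one_{\Out(K,A,A)}+\lambda\one_{\Out(K,A,B)}\quad\text{satisfies}\quad\langle\phi\rangle\ge1-\Big(\frac r{pk}\Big)^p.
\]
\end{lemma}

\begin{proof}
Let $\theta(A)=\max_j\prod_{i\ne j}|A\cap V_i|$, and order the pair so that $\theta(A)\ge\theta(B)$. Choose $\lambda\in[0,1]$ with $\lambda|B\setminus A|=r-|A|$. An entry inside $B$ but not inside $A$ contains a vertex of $B\setminus A$, so there are at most $|B\setminus A|\theta(B)$ such entries. If $j$ attains the maximum in $\theta(A)$, then
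\[
k^p\langle1-\phi\rangle\le\prod_i|A\cap V_i|+(r-|A|)\theta(A)=\big(|A\cap V_j|+r-|A|\big)\prod_{i\ne j}|A\cap V_i|.
\]
The $p$ factors on the right sum to $r$, so their product is at most $(r/p)^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tensor}]
Choose $\sigma\in(s,s_p)$ with $\Phi_p(\sigma)\le\Phi_p(s)+\epsilon/2$. Let $\eta=\epsilon/4$, $N=\lceil2p/\eta\rceil$ and $M=4^N$. For $0\le i\le N$ put $r_i=\lfloor ipk/N\rfloor$ and $x_i=r_i/(pk)$. For large $n$ we have $x_{i+1}-x_i\le\eta/p$.

\smallskip\noindent\emph{Step 1: the exceptional events.}
A coloring $\chi:K\to[M]$ divides the entries of $K$ into at most $M^p$ cells, according to the $p$-tuple of colors of their vertices. Let $\bar G^\chi_e$ be the average of $G$ over the cell of $e$. Let $\cE(K,A,B)$ be the event that, for some $\chi$ in which $A$ and $B$ are unions of color classes,
\begin{equation}\label{eq:event}
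\sum_{e\in\Out(K,A,B)}(\bar G_e^\chi)^2\ge2\big(pk-|A\cup B|+\sigma k\big)\log n.
\end{equation}
For such $\chi$ the set $\Out(K,A,B)$ is a union of cells. So the left side depends only on entries in this set, and it is chi-squared with at most $M^p$ degrees of freedom. Chernoff's bound gives $\PP[\chi^2_D\ge2y]\le y^{D/2}e^{1-y}$ for $y\ge1$. There are $M^{pk}=n^{o(k)}$ colorings and at most $n^{pk-|A\cup B|}$ solutions containing $A\cup B$. Thus Proposition \ref{prop:main} applies with $\pi=n^{-\sigma k+o(k)}$, and \eqref{eq:loss} gives
\[
\PP[\fF]\le n^{-(\sigma-s)k+o(k)}.
\]
Let $\fF'$ be the event that $\sum_{e\subset K}(\bar G^\chi_e)^2\ge2(p+\eta)k\log n$ for some $K$ and $\chi$. The same estimates give $\PP[\fF']\le n^{-\eta k+o(k)}$. It suffices to show that $K=\cA(G)$ has $\Ave(K)\le(\Phi_p(\sigma)+\eta)\beta_n$ outside $\fF\cup\fF'$. The theorem then holds with $c=\frac12\min\{\sigma-s,\eta\}$.

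\smallskip\noindent\emph{Step 2: constraints at every scale.}
For $1\le i\le N$ take a typical $r_i$-split $(A_i,B_i)$ of $K$. Color each vertex of $K$ by its pattern of membership in these $2N$ sets, and put $f_e=|\bar G_e^\chi|/\beta_n$. Then $\Ave(K)\le\langle f\rangle\beta_n$. Since $k^p\beta_n^2=2k\log n$, we have $\langle f^2\rangle\le p+\eta$. The failure of \eqref{eq:event} gives
\[
\big\langle f^2\one_{\Out(K,A,B)}\big\rangle\le p+\sigma-\frac{|A\cup B|}k\qquad\text{for }(A,B)\in\{(A_i,B_i),(A_i,A_i),(B_i,B_i)\}.
\]
Lemma \ref{lem:boxes} therefore provides weights $0\le\phi_i\le1$ with
\begin{equation}\label{eq:weights}
\langle\phi_i\rangle\ge1-x_i^p,\qquad\langle\phi_if^2\rangle\le p(1-x_i)+\sigma.
\end{equation}

The splits at different scales need not be nested, so we pass to a rearrangement. Let $f_*$ be a nonincreasing function on $[0,1]$ whose law under $\nu$ is that of $f$ at a uniform entry. Let $\Psi(x)=\int_x^1f_*^2\,d\nu$. This integral collects the smallest values of $f^2$, of total mass $1-x^p$. Hence $\Psi(x)\le\langle\phi f^2\rangle$ whenever $0\le\phi\le1$ and $\langle\phi\rangle\ge1-x^p$. By \eqref{eq:weights}, $\Psi(x_i)\le p(1-x_i)+\sigma$ for $i\ge1$. Also $\Psi(0)\le p+\eta$. As $\Psi$ is nonincreasing, it follows that $\Psi(x)\le p(1-x)+\sigma+2\eta$ for all $x$. With $a=a(\sigma)$ and $b=b(\sigma)$, Lemma \ref{lem:profile} now gives
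\begin{equation}\label{eq:compare}
\Psi(x)\le\Psi_\sigma(x)+2\eta\qquad\text{for }x\in\{0\}\cup[a,b].
\end{equation}

\smallskip\noindent\emph{Step 3: solving the convex program.}
The function $\gamma=1/u_\sigma$ is positive, nondecreasing and at most $1$. It is constant on $[0,a]$ and on $[b,1]$. By Fubini's theorem and \eqref{eq:compare},
\begin{align*}
\int\gamma f_*^2\,d\nu&=\gamma(0)\Psi(0)+\int_a^b\gamma'(x)\Psi(x)\,dx\\
&\le\gamma(0)\Psi_\sigma(0)+\int_a^b\gamma'(x)\Psi_\sigma(x)\,dx+2\eta
=\int\gamma u_\sigma^2\,d\nu+2\eta=\Phi_p(\sigma)+2\eta.
\end{align*}
Finally $f_*\le\frac12(\gamma f_*^2+u_\sigma)$ by AM--GM. Integrating gives $\langle f\rangle\le\Phi_p(\sigma)+\eta$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Amano} K. Amano, \emph{$k$-subgraph isomorphism on $AC^0$ circuits}, Comput. Complexity 19 (2010).

\bibitem{Beame} P. Beame, \emph{Lower bounds for recognizing small cliques on CRCW PRAM's}, Discrete Appl. Math. 29 (1990).

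\bibitem{BDN} S. Bhamidi, P. S. Dey and A. B. Nobel, \emph{Energy landscape for large average submatrix detection problems in Gaussian random matrices}, Probab. Theory Related Fields 168 (2017).

\bibitem{BGG} S. Bhamidi, D. Gamarnik and S. Gong, \emph{Finding a dense submatrix of a random matrix. Sharp bounds for online algorithms}, Electron. Commun. Probab. 31 (2026); arXiv:2507.19259.

\bibitem{Chukhin} N. Chukhin, \emph{Exhaustive search is hard to beat in constant depth for hyperclique and orthogonal vectors}, arXiv:2611.06231 (2026).

\bibitem{Erba} V. Erba, N. M. Kupferschmid, R. P\'erez Ortiz and L. Zdeborov\'a, \emph{The maximum-average subtensor problem: equilibrium and out-of-equilibrium properties}, preprint (2025).

\bibitem{Frieze} A. M. Frieze, \emph{On the independence number of random graphs}, Discrete Math. 81 (1990).

\bibitem{GJW} D. Gamarnik, A. Jagannath and A. S. Wein, \emph{Hardness of random optimization problems for Boolean circuits, low-degree polynomials, and Langevin dynamics}, SIAM J. Comput. 53 (2024).

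\bibitem{GKW} D. Gamarnik, E. C. K{\i}z{\i}lda\u{g} and L. Warnke, \emph{Optimal hardness of online algorithms for large independent sets}, arXiv:2504.11450.

\bibitem{GL} D. Gamarnik and Q. Li, \emph{Finding a large submatrix of a Gaussian random matrix}, Ann. Statist. 46 (2018).

\bibitem{GM} G. R. Grimmett and C. J. H. McDiarmid, \emph{On colouring random graphs}, Math. Proc. Cambridge Philos. Soc. 77 (1975).

\bibitem{Hastad} J. H\aa stad, \emph{Almost optimal lower bounds for small depth circuits}, STOC 1986.

\bibitem{HK} A. Hegade K. R. and E. C. K{\i}z{\i}lda\u{g}, \emph{Large average subtensor problem: ground-state, algorithms, and algorithmic barriers}, arXiv:2506.17118.

\bibitem{HS} B. Huang and M. Sellke, \emph{Strong low degree hardness for stable local optima in spin glasses}, arXiv:2501.06427.

\bibitem{Jerrum} M. Jerrum, \emph{Large cliques elude the Metropolis process}, Random Structures Algorithms 3 (1992).

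\bibitem{Karp} R. M. Karp, \emph{The probabilistic analysis of some combinatorial search algorithms}, in Algorithms and Complexity, Academic Press, 1976.

\bibitem{LRR} Y. Li, A. Razborov and B. Rossman, \emph{On the $AC^0$ complexity of subgraph isomorphism}, SIAM J. Comput. 46 (2017).

\bibitem{Muroga} S. Muroga, \emph{Threshold Logic and Its Applications}, Wiley, 1971.

\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem{Ros08} B. Rossman, \emph{On the constant-depth complexity of $k$-clique}, STOC 2008.

\bibitem{Ros10} B. Rossman, \emph{Average-Case Complexity of Detecting Cliques}, Ph.D. thesis, MIT, 2010.

\bibitem{Vollmer} H. Vollmer, \emph{Introduction to Circuit Complexity}, Springer, 1999.

\end{thebibliography}

\end{document}
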